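# Local analytic classification of $q$-difference equations for arbitrary slopes and arbitrary $|q|$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ramis, Sauloy and Zhang described the space of isoformal analytic classes of $q$-difference equations by normal forms, by cohomology and by summation, assuming integral slopes and $|q|\neq1$. We drop both assumptions. For $|q|\ne1$ we sum the formal solutions by explicit integrals. The resulting Stokes matrix is a complete invariant and is itself a Birkhoff–Guenther normal form for the modular transform of $q$. The same integrals solve the inverse problem. For $|q|=1$, $q$ not a root of unity, we find the exact condition for formal decompositions to converge, and we classify equations with generic exponents. We show that the space of classes is then either a point or not Borel classifiable by the orbits of any Polish group.

## 1. Introduction

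### 1.1. The problem

**1.1.1. Isoformal classes.** Let $M_0$ be a pure $q$-difference module over $K=\mathbf C(\{z\})$, with slopes $\mu_1<\dots<\mu_k$ of multiplicities $r_1,\dots,r_k$. Let $\mathcal F(M_0)$ be the set of analytic classes of modules equipped with a formal isomorphism with $M_0$. For $|q|>1$, Ramis, Sauloy and Zhang [RSZ] proved that it is an affine space of dimension
$$d=\sum_{i<j}r_ir_j(\mu_j-\mu_i).$$
For *integral* slopes they described it in three ways: by Birkhoff–Guenther normal forms [BG], by the cohomology of a sheaf on $\mathbf E_q=\mathbf C^*/q^{\mathbf Z}$, and by Stokes matrices obtained through summation. Their introduction leaves open non-integral slopes, integral formulas for the sums, an explicit general comparison of normal forms with Stokes matrices, and the case $|q|=1$.

**1.1.2. Earlier work.** Pure modules of arbitrary slopes were classified by van der Put and Reversat [PR]. Bugeaud [Bu] obtained normal forms and Stokes operators in certain non-integral cases; see also [El]. Sauloy [S2] extended the cohomological description to all slopes, and notes that he does not obtain explicit Stokes operators. Marotte–Zhang [MZ] and Dreyfus [Dr] sum formal series solutions for all slopes by iterated Borel–Laplace transformations.

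For $|q|=1$, the closest work is Di Vizio's [DV]. Under the standing hypothesis that $\sum z^m/(q;q)_m$ converges, she determines when formal and analytic classes coincide. Her decomposition by slopes requires a diophantine condition on the exponents. Solutions of certain equations with polynomial coefficients and $|q|=1$ are constructed in [GRW].

**1.1.3. What is left out.** We exclude roots of unity. Our asymptotic expansions are in the sense of Poincaré. For $|q|=1$ and non-generic exponents, we reduce the problem and bound its complexity from below, but we do not list invariants.

### 1.2. Contents of the paper

Section 2 sets up a model for pure modules. Sections 3 and 4 prove the following.

**Theorem A.** *Let $q=e^h$ with $|q|>1$, put $q^*=e^{4\pi^2/h}$, and let the slopes be arbitrary.*

1. *Each class has a unique Birkhoff–Guenther normal form $U$. These forms are in bijection with the first cohomology set of the Stokes sheaf (Theorem 3.3).*
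2. *The formal solution attached to $U$ has a canonical sum on the Riemann surface of the logarithm. It is a finite sum of explicit iterated integrals (Propositions 4.1 and 4.3).*
3. *The monodromy of this sum is a Galoisian Stokes matrix. After conjugation by a Gaussian, it is a normal form for $q^*$. This gives a polynomial isomorphism between the two spaces of normal forms, whose inverse is given by the same integrals for $q^*$ (Theorem 4.2, Proposition 4.3).*
4. *The single-valued sums and elliptic Stokes cocycles of [RSZ] extend to arbitrary slopes, and the cocycles remain complete invariants (Proposition 4.4).*

Section 5 treats the unit circle. Call $\alpha\in\mathbf C^*$ *exceptional* if $\liminf_{m\to+\infty}|q^m-\alpha|^{1/m}=0$. For each $q$, these numbers form a set of Hausdorff dimension zero.

**Theorem B.** *Let $|q|=1$, with $q$ not a root of unity.*

1. *Every module over $K$ is a direct sum of modules with one slope (Theorem 5.1).*
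2. *A decomposition $M_0=M_0'\oplus M_0''$ converges in every module of the formal class if and only if no exponent linking $M_0'$ to $M_0''$ is exceptional (Theorem 5.4). For integral slopes and generic exponents, this gives explicit complete invariants (Corollary 5.5).*
3. *If $\underline{\mathrm{End}}(M_0)$ has no exceptional exponent, $\mathcal F(M_0)$ is a point. Otherwise it admits no Borel classification by the orbits of a Polish group (Theorem 5.6).*

The two theorems combine into one statement. Let $\mathcal T(M_0)$ be the space of solutions of $\underline{\mathrm{End}}(M_0)$ in $\mathbf C((z))/K$. *For every $q$ that is not a root of unity, $\mathcal F(M_0)$ is an affine space of dimension $\dim\mathcal T(M_0)$ if this dimension is finite, and is unclassifiable in the above sense otherwise.* Section 6 gives examples.

The cohomological part of A.1 is Sauloy's theorem, and its normal form is that of [RSZ] descended from a ramified covering. The first sentence of B.3 is essentially Di Vizio's theorem. The remaining statements are new to our knowledge.

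Several ideas are borrowed:

- Gaussian kernels, suggested by Ramis, underlie Zhang's $Gq$-summation [Z, MZ].
- Their link with modularity and Mordell's integral, in rank two, is due to Zhang [RSZ, §7.4]. Related modularity appears in [GW]. Viewing the Stokes data as attached to the elliptic curve alone is also central in work of Kontsevich and Soibelman.
- Averaging in unipotent groups is found in [BK, Y].
- Exploiting polynomial dependence on a complex parameter in small divisor problems is an idea of Il'yashenko and Pérez-Marco [PM]. Here the parameter is $q$ itself.
- Borel reducibility is used for anti-classification in dynamics, for instance in [FG].

### 1.3. General notations

We assume $|q|\ge1$; the case $|q|<1$ follows by inverting the dilatation. We write
$$q=e^h,\quad z=e^x,\quad \omega=2\pi i,\quad q^s=e^{sh},\quad z^s=e^{sx}.$$
Put $\hat K=\mathbf C((z))$ and $\sigma f(x)=f(x+h)$. The system $\sigma X=AX$ corresponds to the module with operator $A^{-1}\sigma$.

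The norm of a matrix is the sum of the moduli of its entries, and $\|\sum X_sz^s\|_\rho=\sum\|X_s\|\rho^s$. The letters $\gamma,\gamma_1,\dots$ denote positive constants.

## 2. Some formal preliminaries

### 2.1. A model for pure modules

A *datum* is a quadruple $D=(h,\nu,C,T)$. Here $\nu=\mathrm{diag}(\mu_1I_{r_1},\dots,\mu_kI_{r_k})$ has size $n$, with rational $\mu_1<\dots<\mu_k$. The matrices $C,T$ are constant, invertible and block diagonal, and
$$TC=e^{\omega\nu}CT.$$
Put $A_0(x)=e^{(x+h/2)\nu}C$ and $c(X)=CXC^{-1}$. On matrix functions, define two commuting algebra automorphisms
$$\tau F(x)=A_0(x)^{-1}F(x+h)A_0(x),\qquad \kappa F(x)=T^{-1}F(x+\omega)T.$$
The block $(i,j)$ has *level* $\mu_j-\mu_i$. Levels add under multiplication. If $f$ has level $\delta$, then
$$\tau^mf(x)=e^{\delta(mx+m^2h/2)}\,c^{-m}f(x+mh)\qquad(m\in\mathbf Z).\tag{2.1}$$
Let $\mathfrak G$ be the group of matrices $I+X$, where $X$ has only positive levels.

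The datum is *standard* if, for some integer $r\ge1$, all $r\mu_i$ are integers, $T^r=I$, and $c$ has no eigenvalue $q^{j/r}$ with $j\in\mathbf Z\setminus\{0\}$. We then put $t=z^{1/r}$, $p=q^{1/r}$, and
$$M_0=\{X\in K[t]^n: X(x+\omega)=TX(x)\},$$
with the operator $A_0^{-1}\sigma$.

**Lemma 2.1.** *Every formal module is the formalization of such an $M_0$. If the slopes are integral, one may take $r=1$.*

*Proof.* We use the formal classification [PR, SV]: a formal module with integral slopes has a matrix $z^\nu C$ with $C$ constant and block diagonal. The eigenvalues of $C$ can be placed in any given set of representatives of $\mathbf C^*/q^{\mathbf Z}$.

Let $r$ be a common denominator of the slopes, and apply this over $\hat K[t]$. Since $p$ is not a root of unity, the set of representatives of $\mathbf C^*/p^{\mathbf Z}$ can be chosen stable under multiplication by $r$-th roots of unity. We obtain a matrix $A_0$.

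The generator of the Galois group acts by $X\mapsto T^{-1}X(x+\omega)$ for some $T=\sum T_jt^j$, and $\sigma(T)A_0=e^{\omega\nu}A_0T$. Comparing valuations shows that $T$ is block diagonal. Then $p^jT_jC=e^{\omega\nu}CT_j$. For $j\ne0$ the spectra of $p^jC$ and $e^{\omega\nu}C$ are disjoint, so $T_j=0$. Hence $T$ is constant and $T^r=I$, and Galois descent concludes. ∎

The same computation shows that, for a standard datum, $\tau$-invariant formal matrices are constant.

### 2.2. The space of classes

Let $\mathcal A\subset\hat{\mathcal A}$ be the algebras of $\kappa$-invariant matrices over $K[t]$ and $\hat K[t]$, so that $\mathcal A=\mathrm{End}_K(M_0)$. Any module of rank $n$ can be realized on the vector space $M_0$, with matrix $A_0U$ for some $U\in\mathcal A^\times$. Gauge transformations act by $U\mapsto\tau(F)UF^{-1}$. A formal isomorphism with $M_0$ is a solution $\hat F\in\hat{\mathcal A}^\times$ of
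$$\tau F=UF.\tag{2.2}$$
Thus
$$\mathcal F(M_0)=\mathcal A^\times\backslash\{\hat F\in\hat{\mathcal A}^\times:\tau(\hat F)\hat F^{-1}\in\mathcal A\},\qquad \mathcal T(M_0)=\ker(\tau-1\mid\hat{\mathcal A}/\mathcal A).$$

Suppose $|q|>1$. By the slope filtration, $\mathcal F(M_0)$ is then the set of $\mathfrak G$-valued $U\in\mathcal A$ modulo $\mathfrak G$-valued gauge transformations. This holds for all slopes [RSZ, §2.3.3]. The class of $U$ is represented by the unique $\mathfrak G$-valued formal solution $\hat F_U$ of (2.2).

## 3. The affine space of classes

In Sections 3 and 4 we assume $\operatorname{Re}h>0$. Data are not assumed standard unless we say so.

### 3.1. Weights

Let $f$ be $\kappa$-invariant and holomorphic on a left half-plane. Choose a block-preserving operator $\Xi$ with $e^{\omega\Xi}(X)=TXT^{-1}$. Expanding $e^{-x\Xi}f$ in a Laurent series gives $f=\sum_m e^{x(\Xi+m)}X_m$, where
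$$e^{x(\Xi+m)}X_m=\int_0^1e^{-\theta\omega(\Xi+m)}f(x+\theta\omega)\,d\theta.\tag{3.1}$$
Splitting along the generalized eigenspaces of $\Xi$, we write $f=\sum_s f_s$. Each *term* $f_s$ is $\kappa$-invariant and equals $e^{sx}$ times a polynomial. Its *weight* is $\operatorname{Re}(sh)/\operatorname{Re}h$, which is $s$ when $s$ is real.

**Lemma 3.1.** *Let $f$ be entire and $\kappa$-invariant, and let $\delta\ge0$. Assume that, in every strip parallel to $\mathbf Rh$, we have $f\to0$ as $\operatorname{Re}x\to-\infty$, and $f=O(|x|^N|z|^\delta)$ for some $N$ as $\operatorname{Re}x\to+\infty$. Then all weights of $f$ lie in $(0,\delta]$. In particular $f=0$ if $\delta=0$.*

*Proof.* By (3.1), each term satisfies the same bounds. On $\mathbf Rh$, the norm of a term of weight $a$ is $|z|^a$ times the norm of a polynomial. ∎

Let $\mathcal B(D)$ be the set of $\kappa$-invariant $\mathfrak G$-valued functions whose part of level $\delta$ has all its weights in the *window* $[0,\delta)$, for every $\delta>0$. Define $\mathcal B'(D)$ likewise with the windows $(0,\delta]$. Both are groups, because weights add. Their elements are the *Birkhoff–Guenther normal forms*.

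Both are also affine spaces of dimension $d$. Indeed, in the block $(i,j)$ of level $\delta$, the dimension of the space of terms of weight $a$ is periodic in $a$. It has period $1$ (multiply by $z$) and period $\delta$ (apply $\tau$). Its sum over $[0,1)$ is $r_ir_j$. As $\delta$ is rational, its sum over either window is $r_ir_j\delta$.

### 3.2. The normal form

**Lemma 3.2.** *Let $U,U'$ be both in $\mathcal B(D)$ or both in $\mathcal B'(D)$. Let $F$ be $\mathfrak G$-valued, $\kappa$-invariant and holomorphic on a left half-plane, with $\tau(F)U=U'F$. Then $F=I$.*

*Proof.* Otherwise, let $f\ne0$ be the part of $F-I$ of lowest level $\delta$. The weights of $\tau f-f$ lie in the window. So $f_s=\tau f_{s-\delta}$ whenever the weight of $s$ is outside the window.

Take $f_s\neq0$. The weights of $s+\delta\mathbf Z$ meet the window exactly once. Hence $f_{s+m\delta}=\tau^mf_s$ either for all $m\ge0$ or for all $m\le0$. By (2.1), these terms are unbounded at every point, contradicting convergence. ∎

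For a standard datum, the Stokes sheaf $\Lambda$ on $\mathbf E_q=\mathbf C/(h\mathbf Z+\omega\mathbf Z)$ consists of the holomorphic $\mathfrak G$-valued functions fixed by $\tau$ and $\kappa$. The local $\kappa$-invariant $\mathfrak G$-valued solutions of (2.2) form a $\Lambda$-torsor.

**Theorem 3.3.** *For a standard datum, the maps $\mathcal B(D)\to\mathcal F(M_0)\to H^1(\mathbf E_q,\Lambda)$ are bijective, and $\dim\mathcal T(M_0)=d$.*

*Proof.* Let $u=Xz^s$ be a term of level $\delta>0$, and put $m=\lfloor s/\delta\rfloor$. Then $u=v+(\tau-1)f$, where $v=\tau^{-m}u$ lies in the window and
$$f=\sum_{l=1}^m\tau^{-l}u\quad(m\ge0),\qquad f=-\sum_{l=0}^{-m-1}\tau^lu\quad(m<0).$$
Fix $\rho>0$. By (2.1), each step towards the window at least halves $\|\cdot\|_\rho$, except in a bounded range of exponents. So $\|v\|_\rho+\|f\|_\rho\le\gamma\|u\|_\rho$, with $\gamma$ independent of $u$.

Summing over terms, we get such a decomposition for every $u$ of level $\delta$, both in $\mathcal A$ and among entire $\kappa$-invariant functions. The gauge transformation $I-f$ replaces the part $u$ of $U$ by $v$ and leaves the lower levels unchanged. By induction on the level and Lemma 3.2, each gauge class meets $\mathcal B(D)$ exactly once, in both settings.

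The first setting gives $\mathcal F(M_0)$. The second gives $H^1(\mathbf E_q,\Lambda)$. Indeed, the pull-back of $\Lambda$ to the Stein curve $\mathbf C^*$ is a successive extension of vector bundles, so every torsor becomes trivial there. Its descent datum is an entire $\kappa$-invariant $U$, defined up to gauge.

It remains to compute $\mathcal T(M_0)$. In positive levels, $\tau-1$ is bijective on formal series. That part of $\mathcal T(M_0)$ is therefore its cokernel on convergent series, which has dimension $d$ by the above. In levels $\le0$, $\tau^{-1}$ contracts series of large valuation. A Neumann series then shows that $\hat f$ converges whenever $(\tau-1)\hat f$ does. ∎

## 4. Summation and the Stokes matrix

### 4.1. The dual datum

Put $h^*=4\pi^2/h$, so that $\operatorname{Re}h^*>0$. Then $D^*=(h^*,\nu,T,C^{-1})$ is a datum; write $\tau_*,\kappa_*$ for its automorphisms. Set
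$$G(x)=e^{x^2\nu/2h},\qquad y=-\omega x/h,\qquad F^*(y)=G(x)^{-1}F(x)G(x).$$
The shifts $x+h$ and $x+\omega$ become $y-\omega$ and $y+h^*$. Moreover $G(x+h)=e^{(x+h/2)\nu}G(x)$ and $G(x+\omega)=e^{-(y+h^*/2)\nu}G(x)$. Finally $y^2/h^*=-x^2/h$ and $-\omega y/h^*=-x$. Hence
$$(\tau F)^*=\kappa_*^{-1}F^*,\qquad(\kappa F)^*=\tau_*F^*,\qquad F^{**}(x)=F(-x).\tag{4.1}$$
Vertical strips in $x$ are strips parallel to $\mathbf Rh^*$ in $y$. In them, $\operatorname{Im}x\to\pm\infty$ means $\operatorname{Re}y\to\pm\infty$.

### 4.2. The integral formula

Call an entire $\mathfrak G$-valued function $F$ *tame* if, in every vertical strip, $G^{-1}FG$ has at most polynomial growth and tends to $I$ as $\operatorname{Im}x\to-\infty$. Tame functions form a group.

Let $\beta=\operatorname{Im}(\omega/h)>0$. Let $L$ be the polynomial in $c$ such that $e^{hL}=c$ and the eigenvalues $\lambda$ of $L$ satisfy $-\beta\le\operatorname{Im}\lambda<0$. Define
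$$Rg(x)=\int_{h/2-i\infty}^{h/2+i\infty}\varphi(w)\,g(x-w)\,dw,\qquad \varphi(w)=\frac{e^{wL}}{h\,(e^{-\omega w/h}-1)}.$$

**Proposition 4.1.** *For $U$ in $\mathcal B(D)$ or $\mathcal B'(D)$, equation (2.2) has a unique tame solution. With $u=G^{-1}(U-I)G$, it is*
$$F_U=G\,(H_0+\dots+H_{k-1})\,G^{-1},\qquad H_0=I,\quad H_{m+1}=R(uH_m).\tag{4.2}$$

*Proof.* Let $g$ be entire and decay faster than any exponential in vertical strips. On the contour, the choice of $L$ gives both $\varphi(w)=O(1+|w|^N)$ and $\varphi(w)=O(e^{\varepsilon\operatorname{Im}w})$, for some $N$ and some $\varepsilon>0$. So $Rg$ is entire. In vertical strips it has polynomial growth and tends to $0$ as $\operatorname{Im}x\to-\infty$.

Since $\varphi(w+h)=c\,\varphi(w)$, the function $c^{-1}Rg(x+h)$ is given by the same integral over $-h/2+i\mathbf R$. The only pole between the two lines is $w=0$, where $\varphi$ has residue $-1/\omega$. Therefore
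$$c^{-1}Rg(x+h)-Rg(x)=g(x).$$

In level $\delta$, $u$ is $e^{\delta x^2/2h}$ times an exponential polynomial. It has Gaussian decay in vertical strips, and so, by induction, has each $uH_m$. Also $uH_{k-1}=0$, by nilpotency. Thus $H=\sum H_m$ satisfies $c^{-1}H(x+h)=(I+u(x))H(x)$. This is (2.2) for $GHG^{-1}$, which is tame.

If $F,F'$ are two tame solutions, $(F^{-1}F')^*-I$ is $\kappa_*$-invariant. It vanishes by Lemma 3.1 applied to $D^*$ with $\delta=0$. ∎

### 4.3. The Stokes matrix and the inverse problem

Define the *Stokes matrix* $S_U=\kappa(F_U)^{-1}F_U$, and put $\mathrm{St}_D(U)=S_U^*$.

**Theorem 4.2.** *The map $\mathrm{St}_D:\mathcal B(D)\to\mathcal B'(D^*)$ is a polynomial isomorphism. Its inverse is*
$$\Psi(V)=\tau(W)^{-1},\qquad\text{where }W(x)=\mathrm{St}_{D^*}(V)(-x).$$

*Proof.* *The target.* Let $U$ be in $\mathcal B(D)$ or $\mathcal B'(D)$. Both $F_U$ and $\kappa F_U$ solve (2.2). So $S_U$ is $\tau$-invariant, and $S_U^*=(\tau_*F_U^*)^{-1}F_U^*$ is $\kappa_*$-invariant.

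Consider the $\mathfrak G$-valued functions of $y$ whose part of level $\delta$ satisfies the bounds of Lemma 3.1 for $D^*$, for each $\delta>0$. They form a group. It contains $F_U^*$ by tameness, and $\tau_*F_U^*$ by (2.1). It therefore contains $S_U^*$, and Lemma 3.1 gives $S_U^*\in\mathcal B'(D^*)$.

By (4.2), each value of $S_U^*$ is polynomial in $U$. Finitely many values determine an element of $\mathcal B'(D^*)$ linearly, so $\mathrm{St}_D$ is polynomial.

*The map $\Psi$.* Let $V\in\mathcal B'(D^*)$, and let $\tilde F$ be its tame solution for $D^*$. Define $F'$ by $(F')^*=\tilde F^{-1}$. By (4.1),
$$(\kappa(F')^{-1}F')^*=V,\qquad W=\tau^{-1}(F')\,F'^{-1},\qquad\tau F'=\Psi(V)F'.$$
By the first step, applied to $D^*$, the function $W$ is $\kappa$-invariant, with weights in $[-\delta,0)$ in level $\delta$. Hence $\tau W$ and its inverse $\Psi(V)$ lie in $\mathcal B(D)$, and $\Psi$ is polynomial.

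*The two compositions.* Suppose $V=\mathrm{St}_D(U)$ with $U\in\mathcal B(D)$. Then $F'F_U^{-1}$ is $\kappa$-invariant and transforms $U$ into $\Psi(V)$. Lemma 3.2 gives $\Psi(V)=U$.

Conversely, let $U=\Psi(V)$ and $Z=F_U^{-1}F'$. Then $\tau Z=Z$, so $Z^*$ is $\kappa_*$-invariant. Moreover $\tau_*(Z^*)V=\mathrm{St}_D(U)Z^*$. Lemma 3.2 for $D^*$ gives $\mathrm{St}_D(U)=V$. ∎

### 4.4. Asymptotic and Galoisian properties

Whenever $T$ has finite order, a pair $(D,U)$ with $U\in\mathcal B(D)$ defines a module over $K$, as in Section 2. By Theorem 3.3, every module is obtained in this way.

**Proposition 4.3.** *For such pairs:*

1. *$F_U$ is asymptotic to $\hat F_U$ on $Q-\mathbf Nh$, for every compact $Q\subset\mathbf C$.*
2. *$S_{U\otimes U'}=S_U\otimes S_{U'}$.*
3. *If $\phi$ is a morphism from $(D,U)$ to $(D',U')$, with graded part $\phi_0$, then $\phi_0S_U=S_{U'}\phi_0$.*

*Consequently each value $S_U(x_0)$ belongs to the local Galois group, defined by the fibre of the graded module at $x_0$.*

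*Proof.* (1) The matrices $U^{\pm1}$ and $\hat F_U$ have nonnegative exponents. Let $F_N$ be the truncation of $\hat F_U$ to exponents $<N$, where $N\ge1$. Then $U^{-1}\tau F_N-F_N$ is a finite sum of terms with exponents $\ge N$. Let $\delta_0$ be the least positive level. The function $E=z^{-N}(F_U-F_N)$ satisfies
$$\|E(x)\|\le\gamma|z|^{\delta_0}\|E(x+h)\|+\gamma\qquad(\operatorname{Re}x\le0).$$
Hence it is bounded on $Q-\mathbf Nh$.

(2) The function $F_U\otimes F_{U'}$ is a tame solution, so uniqueness applies.

(3) The morphism $\phi$ is $\kappa$-invariant and satisfies $\tau(\phi)U=U'\phi$. This equation makes it entire in $x$. Being periodic, it is bounded in vertical strips. It has no negative level, since it respects the slope filtration. Hence $\phi^*-\phi_0^*$ has Gaussian decay in those strips.

Now $Z=F_{U'}^{-1}\phi F_U-\phi_0$ is $\tau$-invariant, and $Z^*$ satisfies the hypotheses of Lemma 3.1 with $\delta=0$, for the dual of $D\oplus D'$. So $\phi F_U=F_{U'}\phi_0$. Applying $\kappa$ and comparing gives (3). ∎

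### 4.5. Single-valued sums

Let $D$ be standard, $U\in\mathcal B(D)$ and $\Gamma=h\mathbf Z+\omega\mathbf Z$. In the variable $t$ the slopes are integral, so the algebraic summation theorem applies ([S1, Theorem 3.7], [RSZ, §6.1]). It says the following. For $a$ outside finitely many cosets of $\Gamma$, depending only on $D$, equation (2.2) has a unique $\mathfrak G$-valued meromorphic $r\omega$-periodic solution $Y_a$ whose poles lie in $a+h\mathbf Z+r\omega\mathbf Z$ and have order $\le r\delta$ in level $\delta$.

**Proposition 4.4.** *There is a unique $\mathfrak G$-valued meromorphic $F_a$ with*
$$\sum_{j=0}^{r-1}\log\bigl(F_a^{-1}\kappa^jY_a\bigr)=0.$$
*It is a $\kappa$-invariant solution of (2.2), that is, a single-valued gauge transformation of $M_0$. Its poles lie in $a+\Gamma$ and have order $\le r\delta$ in level $\delta$. Away from them it is asymptotic to $\hat F_U$. If $a-b\notin\Gamma$, the elliptic cocycle $F_a^{-1}F_b$ determines $U$.*

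*Proof.* In level $\delta$, the equation expresses that part of $F_a$ through products of parts of the $\kappa^jY_a$ and of lower parts of $F_a$, with levels adding up to $\delta$. This gives existence, uniqueness and the bound on the poles.

Applying $\kappa$ and $\tau$ shows that $\kappa F_a$ and $U^{-1}\tau F_a$ satisfy the same equation, so both equal $F_a$. The proof of Proposition 4.3(1) applies to compact sets avoiding $a+\Gamma$.

If $U$ and $U'$ have the same cocycle, then $F'_aF_a^{-1}=F'_bF_b^{-1}$ has no pole. Lemma 3.2 gives $U=U'$. ∎

For $r=1$, these are the sums and privileged cocycles of [RSZ].

## 5. The space of classes when $|q|=1$

In this section $|q|=1$ and the datum is standard. Let $\mathfrak l_j$ be the space of constant block diagonal matrices $X$ with $TXT^{-1}=e^{\omega j/r}X$. It is stable under $c$, and $\tau(Xt^j)=p^jc^{-1}(X)t^j$.

The *exponents* of $\underline{\mathrm{End}}(M_0)$ are the numbers $\alpha p^{-j}$, where $\alpha$ is an eigenvalue of $c$ on $\mathfrak l_j$. They form finitely many classes modulo $q^{\mathbf Z}$, and being exceptional depends only on the class. For integral slopes, they are the classes of the ratios of eigenvalues within each block of $C$, including $1$.

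Let $\mathcal L$ be the group of convergent series $U=I+\sum_{j\ge1}U_jt^j$ with $U_j\in\mathfrak l_j$. For $U\in\mathcal L$, equation (2.2) has a unique formal solution $\hat F_U=I+\sum_{j\geq1}F_jt^j$, given by
$$(p^j-c)F_j=\sum_{0\le i<j}c(U_{j-i}F_i),\qquad F_0=I.\tag{5.1}$$

### 5.1. Decomposition by the slopes

**Theorem 5.1.** *Every class in $\mathcal F(M_0)$ is represented by some $\hat F_U$ with $U\in\mathcal L$. In particular, every module over $K$ is a direct sum of modules with one slope.*

*Proof.* We use the contraction argument familiar from dominated splittings. Let $\hat F$ represent the class. Multiplying by the inverse of a long truncation, we may assume that $\hat F-I$ and $Y=\tau(\hat F)\hat F^{-1}-I$ have only positive exponents.

Since $|q|=1$, (2.1) shows that, for small $\rho$, the operator $\tau$ has norm $\le1/2$ in positive levels, and $\tau^{-1}$ has norm $\le1/2$ in negative levels. Define $J$ as $-\sum_{m\ge0}\tau^m$ in positive levels, $\sum_{m\ge1}\tau^{-m}$ in negative levels, and $0$ in level zero. Then $\|J\|\le2$ and $(\tau-1)JZ=Z-Z^0$, where $Z^0$ is the part of level zero.

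In the Banach algebra of elements of $\mathcal A$ with positive exponents and finite norm, consider the equation
$$Z=-Y-(JZ+Z-Z^0)Y-Z^0\,JZ.$$
Choose $\rho$ so small that $\varepsilon=\|Y\|_\rho\le1/14$. The right side then preserves the ball of radius $2\varepsilon$ and is $11\varepsilon$-Lipschitz there.

For its fixed point, $F=I+JZ$ and $U=I-Z^0\in\mathcal L$ satisfy $\tau(F)(I+Y)=UF$. So $\hat F_U^{-1}F\hat F$ is $\tau$-invariant, hence constant, hence equal to $I$. ∎

### 5.2. Two lemmas on small divisors

**Lemma 5.2.** *Suppose $\alpha$ is not exceptional and $q^m\ne\alpha$ for all $m\ge1$. Then there is $\gamma$ such that $\prod_{m=1}^N|q^m-\alpha|\ge\gamma^{-N}$ for all $N$.*

Such estimates go back to Hardy and Littlewood; see [DLPS]. We give a proof because we need no condition on $q$. Proposition 1.1 in the arXiv version of [DV] lists the convergence of $\sum z^m/(q;q)_m$ as also necessary. The lemma shows that it is not, which is harmless there since that convergence is a standing hypothesis.

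*Proof.* We may assume $|\alpha|=1$. Write $q=e^{\omega\theta}$ and $\alpha=e^{\omega\vartheta}$. Let $\langle\cdot\rangle$ be the distance to $\mathbf Z$, and put $a_m=\langle m\theta-\vartheta\rangle$, which is comparable to $|q^m-\alpha|$. By hypothesis $a_m\ge e^{-bm}$ for some $b>0$. We use the following fact.

$(*)$ If $l+1$ points of $\mathbf R/\mathbf Z$ are $\varepsilon$-separated, the product of their distances to $\vartheta$, omitting the smallest, is at least $l!\,(\varepsilon/2)^l$.

Indeed, the $(i+1)$-th smallest distance is at least $i\varepsilon/2$.

Let $v\in[1,N]$ minimize $\eta=\langle v\theta\rangle$. The points $\theta,\dots,N\theta$ are then $\eta$-separated. For $0<m<v$, let $v'$ and $m'$ be the integers nearest to $v\theta$ and $m\theta$. By minimality $v'm\ne m'v$, so
$$1\le m\eta+v\langle m\theta\rangle\le2v\langle m\theta\rangle.$$
Thus any $v$ consecutive points are $1/(2v)$-separated.

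Cut $[1,N]$ into $M=\lceil N/v\rceil$ intervals of at most $v$ integers; note that $Mv\le2N$. By $(*)$, the product over one interval, omitting its smallest factor, is at least $l!/(4v)^l\ge(4e)^{-v}$, where $l<v$. Together these factors contribute at least $(4e)^{-2N}$.

There remain $M$ factors. Reducing $m$ modulo $v$ into $[1,v]$ gives $a_m\ge e^{-bv}-M\eta$. If $M\eta\le e^{-bv}/2$, their product is at least $(e^{-bv}/2)^M$. Otherwise, $(*)$ and $(M-1)!\ge(M/e)^{M-1}$ bound it below by
$$e^{-bN}\Bigl(\frac{M\eta}{2e}\Bigr)^{M-1}\ge e^{-bN}\Bigl(\frac{e^{-bv}}{4e}\Bigr)^M.$$
Both bounds have the required form. ∎

Next we replace $p$ by a complex variable $\xi$, and put
$$\Delta_N(\xi)=\prod_{j=1}^N\det(\xi^j-c\mid\mathfrak l_j).$$

**Lemma 5.3.** *Let $\mathcal U_j$ be linear maps sending each $\mathfrak l_i$ to $\mathfrak l_{i+j}$, with $\|\mathcal U_j\|\le\gamma^j$. Let $X_0\in\mathfrak l_0$, and define $X_j(\xi)\in\mathfrak l_j$ by*
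$$(\xi^j-c)X_j=\sum_{i<j}\mathcal U_{j-i}X_i.$$
*Then $Q_N=\Delta_NX_N$ is a polynomial in $\xi$, and $\|Q_N(\xi)\|\le\gamma_1^N\|X_0\|$ for $|\xi|^N\le2$, with $\gamma_1$ independent of $N$.*

*Proof.* By Cramer's rule,
$$Q_j=\mathrm{adj}(\xi^j-c\mid\mathfrak l_j)\sum_{i<j}\frac{\Delta_{j-1}}{\Delta_i}\,\mathcal U_{j-i}Q_i.$$
For $j\le N$, each determinant and each adjugate is bounded by a constant. So $\|Q_j\|\le\sum_{i<j}\gamma_2^{j-i}\|Q_i\|$, and $\gamma_1=2\gamma_2$ works. ∎

### 5.3. The splitting theorem

A decomposition $M_0=M_0'\oplus M_0''$ is given by a constant projector $\Pi$ commuting with $\nu$, $C$ and $T$. Write $\mathfrak l_j=\mathfrak l_j'\oplus\mathfrak l_j''$, where $\mathfrak l_j'$ commutes with $\Pi$ and $\mathfrak l_j''$ exchanges its image and kernel. The exponents coming from the $\mathfrak l''_j$ are said to *link* $M_0'$ and $M_0''$. Factor $\Delta_N=\Delta_N'\Delta_N''$ accordingly.

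**Theorem 5.4.** *The direct sum map $\mathcal F(M_0')\times\mathcal F(M_0'')\to\mathcal F(M_0)$ is bijective if and only if no linking exponent is exceptional.*

Nothing is assumed about $q$ or about the other exponents.

*Proof.* The map is clearly injective, and $\hat F\Pi\hat F^{-1}$ converges for every class in its image.

Assume that no linking exponent is exceptional. Let $U\in\mathcal L$ and $P=\hat F_U\Pi\hat F_U^{-1}=\sum P_jt^j$. It suffices to prove that $P$ converges. Indeed, $F=P\Pi+(I-P)(I-\Pi)$ then lies in $\mathcal L$ and satisfies $F\Pi=PF$, so $F^{-1}\hat F_U$ commutes with $\Pi$.

The equation $\tau P=UPU^{-1}$ is a recursion as in Lemma 5.3, with $P_0=\Pi$. Replacing $p$ by $\xi$ defines rational functions $P_N(\xi)$ and polynomials $Q_N=\Delta_NP_N$.

*Step 1: $\Delta''_NP_N$ is a polynomial.* For $\xi$ outside a countable set, (5.1) can be solved with $\xi$ in place of $p$. By uniqueness, $P(\xi)$ is the conjugate of $\Pi$ by that solution. Hence $P(\xi)^2=P(\xi)$, that is,
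$$\Pi P_N\Pi-(I-\Pi)P_N(I-\Pi)=-\sum_{0<j<N}P_jP_{N-j}.$$
This gives the $\mathfrak l'_N$-component of $P_N$ without any division. The linear recursion gives the $\mathfrak l_N''$-component by inverting $\xi^N-c$ on $\mathfrak l_N''$ only. By induction, $P_N$ has poles only at zeros of $\Delta_N''$. So $\Delta_N'$ divides $Q_N$, provided $\Delta_N'$ and $\Delta_N''$ are coprime.

In general, replace $C$ by $C(\lambda\Pi+I-\Pi)$, with $\lambda\in\mathbf C^*$. This leaves $\Delta_N'$ unchanged and multiplies the eigenvalues on $\mathfrak l_j''$ by $\lambda^{\pm1}$. Coprimality then holds for all but finitely many $\lambda$. Since $Q_N$ is polynomial in $\xi$ and $\lambda^{\pm1}$, divisibility persists at $\lambda=1$.

*Step 2: the maximum principle.* Fix $\varepsilon\in(0,\log2]$ such that no eigenvalue of $c$ has modulus in $(1,e^{2\varepsilon})$. On the circle $|\xi|=e^{\varepsilon/N}$, every eigenvalue $\alpha$ of $c$ satisfies $|\xi^j-\alpha|\ge\varepsilon j/N$ for $1\le j\le N$. Hence
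$$|\Delta_N'(\xi)|\ge\bigl(\varepsilon^NN!/N^N\bigr)^{n^2}\ge(\varepsilon/e)^{n^2N}.$$
By Lemma 5.3, the polynomial $\Delta_N''P_N=Q_N/\Delta_N'$ is bounded by $\gamma^N$ on this circle. It is therefore bounded by $\gamma^N$ at the interior point $\xi=p$.

Lemma 5.2, applied to each class of $j$ modulo $r$ and each eigenvalue, gives $|\Delta_N''(p)|\ge\gamma_1^{-N}$. So $\|P_N(p)\|\le(\gamma\gamma_1)^N$, and $P$ converges.

*Converse.* Let $\alpha p^{-j}$ be an exceptional linking exponent, with $0\le j<r$. Choose an eigenvector $X$ of $c$ for $\alpha$ in $\Pi\mathfrak l_j(I-\Pi)$ or in $(I-\Pi)\mathfrak l_j\Pi$. There is a divergent series $\hat g=\sum_{m\ge1}g_mz^m$ such that $(q^m-\alpha p^{-j})g_m$ is bounded. Then $\hat F=I+\hat gt^jX$ defines a class, and $\hat F\Pi\hat F^{-1}=\Pi\pm\hat gt^jX$ diverges. ∎

**Corollary 5.5.** *Suppose $r=1$ and $C=\mathrm{diag}(\lambda_1,\dots,\lambda_n)$. Suppose that $\lambda_a/\lambda_b$ is not exceptional whenever $a\ne b$ lie in the same block. Then every system in the formal class is analytically diagonalizable, and*
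$$\hat F_U\longmapsto\bigl(\log(\hat F_U)_{aa}\bigr)_{1\le a\le n}\qquad(U\in\mathcal L)$$
*induces a bijection from $\mathcal F(M_0)$ to $\mathcal T(M_0)=\ker(\sigma-1\mid\hat K/K)^n$.*

*Proof.* Repeated use of the preceding proof gives $\hat F_U=F\cdot\mathrm{diag}(e^{\hat g_a})$, with $F\in\mathcal L$ and $\hat g_a\in z\mathbf C[[z]]$. Thus $\log(\hat F_U)_{aa}-\hat g_a$ converges. Such a diagonal matrix defines a class exactly when all $(\sigma-1)\hat g_a$ converge. Two of them define the same class exactly when the $\hat g_a$ agree modulo $K$. The off-diagonal entries contribute nothing to $\mathcal T(M_0)$, by the hypothesis in level zero and by the operator $J$ in the other levels. ∎

### 5.4. The dichotomy

Let $E_1$ be the relation on arrays $(\epsilon_{l,i})_{l,i\ge1}$ of zeros and ones under which two arrays are equivalent if all but finitely many of their rows coincide. Kechris and Louveau [KL] proved the following. Given a Borel action of a Polish group on a standard Borel space, no Borel map to that space turns $E_1$-equivalence exactly into equality of orbits.

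We give $\mathcal L$ the topology of coefficientwise convergence.

**Theorem 5.6.**

1. *If no exponent is exceptional, $\mathcal F(M_0)$ is a point and $\mathcal T(M_0)=0$.*
2. *Otherwise $\dim\mathcal T(M_0)=\infty$, and there is a continuous map $\epsilon\mapsto U_\epsilon\in\mathcal L$ such that $U_\epsilon$ and $U_{\epsilon'}$ define the same class if and only if $\epsilon\,E_1\,\epsilon'$. Hence no Borel map on $\mathcal L$ classifies $\mathcal F(M_0)$ by the orbits of a Borel action of a Polish group.*

*Proof.* (1) Lemma 5.2 gives $|\Delta_N(p)|\ge\gamma^{-N}$. By Lemma 5.3 applied to (5.1), every $\hat F_U$ converges, and Theorem 5.1 shows that $\mathcal F(M_0)$ is a point. In nonzero levels, $J$ inverts $\tau-1$ on both $\mathcal A$ and $\hat{\mathcal A}$. In level zero, the inverse of $p^j-c$ on $\mathfrak l_j$ grows at most exponentially in $j$. So $\mathcal T(M_0)=0$.

(2) Take $X\in\mathfrak l_j\setminus\{0\}$, with $0\le j<r$, such that $c(X)=\alpha X$ and $\alpha p^{-j}$ is exceptional. Choose pairwise distinct integers $m_{l,i}\ge1$ such that $|q^m-\alpha p^{-j}|\le l^{-m}$ for $m=m_{l,i}$. Put
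$$\hat f_\epsilon=\Bigl(\sum_{l,i}\epsilon_{l,i}\,(lz)^{m_{l,i}}\Bigr)t^jX.$$
The series $(\tau-1)\hat f_\epsilon$ has bounded coefficients. All scalar multiples of $X$ commute. Therefore $U_\epsilon=\exp((\tau-1)\hat f_\epsilon)$ lies in $\mathcal L$, depends continuously on $\epsilon$, and has formal solution $\exp\hat f_\epsilon$.

The classes of $U_\epsilon$ and $U_{\epsilon'}$ agree if and only if $\exp(\hat f_\epsilon-\hat f_{\epsilon'})$ converges, that is, if and only if $\hat f_\epsilon-\hat f_{\epsilon'}$ converges. This happens exactly when $\epsilon$ and $\epsilon'$ differ in only finitely many rows $l$.

Finally, the indicator arrays of the columns give divergent series with disjoint supports. These are infinitely many independent elements of $\mathcal T(M_0)$. ∎

Case (2) rules out Borel normal forms and countable complete families of Borel numerical invariants. It also rules out a Borel classification by holomorphic cocycles on a fixed countable covering, modulo coboundaries. So none of the three descriptions of [RSZ] extends to it in such a form. Corollary 5.5 is consistent with this, since its invariants are only defined modulo convergent series.

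## 6. Examples of the Stokes phenomenon

We return to $|q|>1$.

### 6.1. The $q$-Euler equation

Take $\nu=\mathrm{diag}(0,1)$, $C=T=I$ and $U_{12}=1$. Equation (2.2) reads $q^{1/2}z\,\sigma f-f=1$, with formal solution $-\sum_{m\geq0}q^{m^2/2}z^m$. Here $L=-\omega/h$, and (4.2) is Mordell's integral [M]:
$$f(x)=\frac1h\int_{h/2-i\infty}^{h/2+i\infty}\frac{e^{(w^2-2xw)/2h}}{1-e^{\omega w/h}}\,dw.$$
The denominator cancels in $f(x)-f(x+\omega)$, leaving a Gaussian integral. We find
$$\mathrm{St}_D(U)_{12}=-i\sqrt{2\pi/h}\;e^{y+h^*/2}.$$

### 6.2. Modular relations

In any rank and for any slopes, put $Z_a=F_U^{-1}F_a$, with $F_a$ as in Proposition 4.4. Then $\tau Z_a=Z_a$ and $\kappa Z_a=S_UZ_a$. So $Z_a^*$ is a $\kappa_*$-invariant meromorphic solution of the $q^*$-difference system $\mathrm{St}_D(U)$.

The identity $F_U=F_aZ_a^{-1}$ thus factors the entire function (4.2) into a solution for $q$ and a solution for $q^*$. In the example of §6.1, it is a relation of the type found by Mordell [RSZ, §7.4].
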